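\documentclass[10pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{theorem}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\half}{\tfrac{1}{2}}
\newcommand{\bt}{\theta^{\circ}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Truncated Szeg\H{o} functions and the M\"obius function in short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Riemann Hypothesis (RH) gives square-root cancellation in sums of the M\"obius function, up to a factor $x^\eps$. For primes in short intervals much more is known: in 1943 Selberg deduced from RH a mean-square estimate of exactly the right order. The corresponding estimate for the M\"obius function has remained open, because the natural proof needs a negative moment of $\zeta$ that RH is not known to control.

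We prove this estimate, and a matching lower bound, assuming only RH. We regard $1/\zeta$ as the Szeg\H{o} function of the weight $|\zeta|^2$, and compare its Fourier truncations with an explicit model. We also show on RH that sums of the M\"obius function over intervals of length $H\le x^{1-\eps}$ have variance $O(H\sqrt{\log x})$ at every scale, that each such sum is $O(\sqrt{x}(\log x)^{5/4})$, and that there is cancellation in every interval that is long compared with $\sqrt{x}(\log x)^{1/4}$.
\end{abstract}

\section{Introduction}

The M\"obius function $\mu$ is expected to behave like a sequence of random signs on the squarefree integers. The simplest test of this is the size of its sum over an interval. Writing $M(x)=\sum_{n\le x}\mu(n)$, one expects $M(x+H)-M(x)$ to be typically of size $\sqrt H$.

The standard approach is to pass to the generating function $1/\zeta$. Under the Riemann Hypothesis (RH) it is analytic to the right of the critical line, and this gives the expected cancellation up to a factor $x^\eps$. To remove that factor one has to work at a distance of about $1/\log x$ from the line.

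For the primes this can be done, because their generating function $-\zeta'/\zeta$ is a sum over the zeros of $\zeta$. The function $1/\zeta$ is a product over the zeros, and a rare cluster of zeros can make it enormous. Gonek \cite{Gonek89} conjectured that nevertheless
\begin{equation}\label{eq:Gonek}
\int_T^{2T}\Big|\zeta\Big(\half+\frac1{\log T}+it\Big)\Big|^{-2k}\dd t\ll T(\log T)^{k^2}.
\end{equation}
Improving on \cite{BuiFlorea24}, Bui, Florea and Heycock \cite{BFH26} recently proved this on RH for $0<k<1/2$. Sums of $\mu$ call for $k=1/2$, and their variance calls for $k=1$.

We avoid \eqref{eq:Gonek}. A sum over $n\le x$ sees only the frequencies $\log n\le\log x$ of $1/\zeta$, so it is enough to understand Fourier truncations of $1/\zeta$. These turn out to be far less sensitive to clusters of zeros than $1/\zeta$ itself.

\subsection{Dirichlet polynomial result}

Our Szeg\H{o} function viewpoint comes from Wormell's study of least-squares approximation with respect to a weight $|\eta|^2$ on the circle \cite{Wormell23}. She shows that the least-squares projection is conjugate to plain Fourier truncation through a triangular, asymptotically banded factor of the weight, which is governed by the Szeg\H{o} function $\theta=1/\eta$. Two steps in her argument have analogues here. The first is to bound the true factor by dividing out an explicit model and estimating what is left. The second \cite[Lemma~4.8]{Wormell23} is to express the defect ``$1-\eta\cdot(\text{truncation of }\theta)$'' through the Fourier coefficients of $\theta$ that were discarded.

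We take the weight $|\zeta(\half+it)|^2$. On RH its Szeg\H{o} function is, up to a unimodular factor accounting for the pole,
\[ \theta(s)=\frac{1}{\zeta(s)}, \]
whose Fourier coefficients are $\mu(n)/\sqrt n$. (The analogy between $\zeta$ and Szeg\H{o}'s prediction theory is an old one: see \cite{Burnol02}.) This weight has zeros, so no theorem of \cite{Wormell23} applies to it. An analogue of the first step, with a partial Euler product as the model, gives our upper bounds. An analogue of the second gives our lower bound: the defect equals $1$ at each zero of $\zeta$, so the discarded coefficients cannot be small.

For a smooth cutoff $\phi$, as defined in Section~\ref{s:Setup}, the truncations of $\theta$ are the Dirichlet polynomials
\[ \Theta_{\phi,L}(s)=\sum_{n\ge1}\frac{\mu(n)}{n^s}\,\phi\Big(\frac{\log n}{L}\Big). \]
They obey Gonek's bound for every $k$, even when their length is an arbitrarily large power of $T$.

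\begin{theorem}\label{t:Moments}
Assume RH. Let $\phi$ be a cutoff, $k>0$ and $A\ge1$. Then for $T\ge3$ and $A^{-1}\le L/\log T\le A$,
\[ \int_T^{2T}|\Theta_{\phi,L}(\half+it)|^{2k}\,\dd t\ll_{\phi,k,A}T(\log T)^{k^2}. \]
\end{theorem}

\subsection{The arithmetic picture}

For the primes, RH has three classical consequences. Von Koch \cite{Koch01} bounded the error in the prime number theorem by $O(\sqrt x\log^2x)$. Cram\'er \cite{Cramer20} found primes in every interval of length $C\sqrt x\log x$. Selberg \cite{Selberg43} proved the mean-square estimate
\begin{equation}\label{eq:SelbergPrimes}
\int_1^{T^4}\Big|\sum_{x<n\le x+x/T}\Lambda(n)-\frac xT\Big|^2\frac{\dd x}{x^2}\ll\frac{\log^2T}{T}.
\end{equation}
This is the true order of magnitude, and it remains so on ranges $T^a\le x\le T^{a+2}$ \cite{GoldstonGonek90}.

Less is known for $\mu$. On RH, Soundararajan \cite{Sound09a} sharpened work of Maier and Montgomery \cite{MaierMontgomery09} to $M(x)\ll\sqrt x\exp((\log x)^{1/2}(\log\log x)^{14})$, and there are further improvements in \cite{BuiFlorea24,BFH26}. To our knowledge, cancellation in every interval was known on RH only for $H\ge\sqrt x(\log x)^C$, with $C$ larger than the exponent obtained below. See \cite{Harper23,WangXu24} for a discussion, and for what follows from stronger conjectures.

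For the variance
\[ V(X,H)=\frac1X\int_X^{2X}|M(x+H)-M(x)|^2\,\dd x, \]
the conjecture of Good and Churchhouse \cite{GoodChurchhouse68} predicts $V(X,H)\sim 6H/\pi^2$ when $H\to\infty$ with $H\le X^{1-\eps}$. A function field version is proved in \cite{KeatingRudnick16}. Matom\"aki and Radziwi\l\l\ \cite{MR16} proved unconditionally that $V(X,H)=o(H^2)$. On RH the classical bound is $O(HX^\eps)$. For the Liouville function, Chinis \cite{Chinis22} improved this on RH to $O(H(\log X)^6)$ in the range
\[ H\le\exp\Big(\sqrt{(\half-o(1))\log X\log\log X}\Big). \]
When $H$ is a power of $X$, we know of no earlier bound on RH that has the conjectured order, even after the averaging over scales in \eqref{eq:SelbergPrimes}.

\subsection{Main result on the M\"obius function}

We obtain counterparts of all three theorems on primes.

\begin{theorem}\label{t:Main}
Assume RH, and fix $0\le a<b$ and $0<\eps<1$. The following hold for all large $T$, $X$ and $x$.
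\begin{enumerate}[a.]
\item We have
\[ \int_{T^a}^{T^b}\Big|M\Big(x+\frac xT\Big)-M(x)\Big|^2\frac{\dd x}{x^2}\ll_b\frac{\log T}{T}. \]
If $b-a>1$, then the integral is also $\gg_{a,b}(\log T)/T$.
\item For $1\le H\le X^{1-\eps}$,
\[ V(X,H)\ll_\eps H\sqrt{\log X}. \]
\item Let $\Delta=\sqrt x(\log x)^{1/4}$. For $1\le H\le x^{1-\eps}$,
\[ |M(x+H)-M(x)|\ll_\eps\Delta\log(2+H/\Delta). \]
In particular this sum is $O_\eps(\sqrt x(\log x)^{5/4})$, and it is $o(H)$ as soon as $H/\Delta\to\infty$.
\end{enumerate}
\end{theorem}

Part~a is the M\"obius analogue of Selberg's theorem. The Good--Churchhouse conjecture predicts the value $\frac6{\pi^2}(b-a)(\log T)/T$ for the integral. The upper bound gives square-root cancellation with no loss at all: with $H=x/T$, we have $|M(x+H)-M(x)|\le K\sqrt H$ outside a set of $x\in[1,T^b]$ of logarithmic density $O_b(K^{-2})$. The lower bound shows that in mean square there is no further cancellation.

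The theorem does not prove the Good--Churchhouse conjecture itself. We do not obtain the constant $6/\pi^2$, and at a single scale part~b loses a factor $\sqrt{\log X}$. The two restrictions on the ranges have natural explanations. Part~c with $H=x$ would imply that the zeros of $\zeta$ have bounded multiplicity. The condition $b-a>1$ appears because $\zeta$ has bandwidth $\log T$ at height $T$, and the reciprocal of a polynomial of degree $n$, such as $1-z^n$, can have $n-1$ consecutive vanishing coefficients.

The proofs draw on several ideas from the theory of $\zeta$. Contours adapted to the local behaviour of $\zeta$ were used in \cite{MaierMontgomery09,Sound09a}. Our division of the primes into blocks, and the proof of Theorem~\ref{t:Model} below, follow Harper's refinement \cite{Harper13} of Soundararajan's moment method \cite{Sound09b}; see also \cite{RS15}. Rodgers \cite{Rodgers17} used superexponential tail bounds of the same kind to control ratios of zeta values. Evaluating a band-limited defect at the zeros is Radziwi\l\l's method for bounding mollification errors from below \cite{Radziwill12}.

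\subsection{Paper plan}

Section~\ref{s:Setup} defines the model and states three results about it. Section~\ref{s:Triangular} derives the formula for the defect from the triangular and banded structure of multiplication by $\zeta$. In Section~\ref{s:Polynomial} we divide out the model and prove Theorem~\ref{t:Moments}, and in Section~\ref{s:Intervals} we deduce Theorem~\ref{t:Main}. The moments of the model are bounded in the Appendix.

\section{Detailed setup and theorems}\label{s:Setup}

From now on $T$ is large, $\ell=\log T$, and $s=\half+it$ unless we say otherwise. The letters $C,c$ denote positive constants whose values may change from line to line.

A \emph{cutoff} is a real function $\phi\in C_c^\infty(\R)$ whose transform $\hat\phi(u)=\int\phi(v)e^{uv}\,\dd v$ satisfies
\begin{equation}\label{eq:Cutoff}
|\hat\phi(u)|\le C\exp\big(C|\Re u|-c|u|^{9/10}\big),\qquad u\in\C.
\end{equation}
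Repeated integration by parts gives \eqref{eq:Cutoff} for compactly supported functions in the Gevrey class of order $10/9$. Hence there are cutoffs with values in $[0,1]$ that equal $1$ on a given compact interval and vanish outside a given neighbourhood of it \cite[\S1.3--1.4]{Hormander}. Whenever we prescribe where a cutoff equals $1$ and where it vanishes, we take it to have values in $[0,1]$.

For a Dirichlet series $F(s)=\sum f(n)n^{-s}$, define the Fourier truncation
\begin{equation}\label{eq:Truncation}
\D_{\phi,L}F(s)=\sum_{n\ge1}\frac{f(n)}{n^s}\,\phi\Big(\frac{\log n}L\Big)=\frac1{2\pi i}\int_{\Re u=u_0}F\Big(s+\frac uL\Big)\hat\phi(u)\,\dd u.
\end{equation}
The second equality is Fourier inversion, valid when the series converges absolutely at $s+u_0/L$. Thus $\Theta_{\phi,L}=\D_{\phi,L}\theta$. We omit the subscript $L$ when $L=\ell$.

We now define the model. For integers $j\ge1$ let
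\[ y_j=T^{2^{-j}},\qquad P_j(z)=\sum_{y_{j+1}<p\le y_j}p^{-z},\qquad \bt_j(t)=\prod_{p\le y_j}\big(1-p^{-1/2-it}\big). \]
We call the primes in $(y_{j+1},y_j]$ the $j$th \emph{block}. By Mertens' theorem, the sum of $1/p$ over any block is $O(1)$. We will use the rectangles
\begin{align*}
R_j&=\{u\in\C:|\Re u|\le5\cdot2^j,\ |\Im u|\le10\cdot2^{5j/4}\},\\
R_j'&=\{u\in\C:|\Re u|\le4\cdot2^j,\ |\Im u|\le8\cdot2^{5j/4}\}.
\end{align*}
The $j$th block is \emph{tame at} $t\in\R$ if
\[ |P_j(\half+it+u/\ell)|\le2^{3j/4}\quad\text{for all }u\in R_j. \]
Let $J(t)$ be the least $j\ge1$ such that every block with index at least $j$ is tame at $t$. It exists because the blocks are eventually empty. The model and its envelopes are
\[ \bt(t)=\bt_{J(t)}(t),\qquad m(t)=2^{J(t)},\qquad W_B(t)=e^{Bm(t)}|\bt(t)|. \]
All of these depend on $T$.

The first result says that the model dominates every truncation of $\theta$ pointwise.

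\begin{theorem}\label{t:Pointwise}
Assume RH. For each cutoff $\phi$ and $A\ge1$ there is $B>0$ such that
\[ |\Theta_{\phi,L}(\half+it)|\le W_B(t) \]
whenever $T/2\le t\le3T$ and $A^{-1}\le L/\ell\le A$.
\end{theorem}

The second, which is unconditional, says that the factor $e^{Bm(t)}$ costs only a constant on average.

\begin{theorem}\label{t:Model}
For $B,k>0$ and all $h\in\R$,
\[ \int_0^{3T}W_B(t)^kW_B(t+h)^k\,\dd t\ll_{B,k}T\exp\Big(\frac{k^2}4\sum_{p\le T}\frac{|1+p^{-ih}|^2}{p}\Big). \]
\end{theorem}

The third says that every sufficiently wide band of frequencies carries its share of $\theta$.

\begin{theorem}\label{t:Band}
Assume RH, and let $a\ge0$ and $b>a+1$. There is a cutoff $\psi$ with $|\psi|\le1$, whose restriction to $[0,\infty)$ is supported in a compact subset of $(a,b)$, such that
\[ \int_{T/2}^{3T}|\Theta_\psi(\half+it)|^2\,\dd t\gg_{a,b}T\log T. \]
\end{theorem}

We will use the following classical results. All but the first assume RH.

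\begin{itemize}
\item The mean value theorem \cite{MV74}: for any interval $I$,
\begin{equation}\label{eq:MVT}
\int_I\Big|\sum_{n\le N}c_nn^{-it}\Big|^2\dd t=(|I|+O(N))\sum_{n\le N}|c_n|^2.
\end{equation}
\item Littlewood's bounds \cite[\S14.2, \S14.25]{Titchmarsh}: for each $\eps>0$ we have $M(x)\ll x^{1/2+\eps}$, and $\theta(\sigma+it)\ll(2+|t|)^\eps$ for $\sigma\ge\half+\eps$. Moving the line in \eqref{eq:Truncation} so that $u_0$ is a small multiple of $L$, we obtain
\begin{equation}\label{eq:Crude}
\Theta_{\phi,L}(\half+it)\ll_{\phi,\eps}e^{\eps L}(2+|t|)^\eps,\qquad t\in\R,\ L\ge1.
\end{equation}
\item In the partial fraction expansion of $\zeta'/\zeta$ \cite[\S2.12]{Titchmarsh} each zero contributes a positive real part to the right of the critical line, so
\begin{equation}\label{eq:Monotone}
\Re\frac{\zeta'}{\zeta}(\sigma+i\tau)\ge-C\log\tau,\qquad\sigma>\half,\ \tau\ge3.
\end{equation}
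\item Selberg's approximation (\cite{Selberg44}, \cite[\S14.21]{Titchmarsh}). Let $\tau\ge3$, $4\le y\le\tau^2$ and $\sigma_1=\half+1/\log y$. Put
\[ \Sigma_y(z)=\sum_{2\le n\le y^2}\frac{\Lambda(n)}{n^z\log n}\min\Big(1,2-\frac{\log n}{\log y}\Big),\qquad E=\frac{|\Sigma_y'(\sigma_1+i\tau)|+\log\tau}{\log y}. \]
Then, with $S(\tau)=\pi^{-1}\arg\zeta(\half+i\tau)$ as usual,
\begin{align}
\log\zeta(\sigma+i\tau)&=\Sigma_y(\sigma+i\tau)+O(E)\qquad(\sigma\ge\sigma_1),\label{eq:SelbergLog}\\
\pi S(\tau)&=\Im\Sigma_y(\sigma_1+i\tau)+O(E).\label{eq:SelbergS}
\end{align}
Here \eqref{eq:SelbergLog} is the integrated form of the estimate $\zeta'/\zeta=\Sigma_y'+O(y^{1/2-\sigma}E\log y)$ proved there.
\end{itemize}

\section{Triangular factorisation}\label{s:Triangular}

Order the functions $n^{-s}$ by their frequency $\log n$. Multiplication by $\zeta$ can only raise frequencies, so it is a triangular operator, with inverse given by multiplication by $\theta$. At height $T$ it is also essentially banded: it raises frequencies by little more than $\ell$. The next proposition is a form of this standard fact.

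\begin{proposition}\label{p:Banded}
Fix $\alpha\ge0$, $\beta>0$ and a cutoff $\chi$ equal to $1$ on $[0,\alpha+1+\beta]$. If $F(s)=\sum_{d\le T^\alpha}f(d)d^{-s}$ with $|f(d)|\le1$, then for $T\le t\le3T$,
\[ \D_\chi(\zeta F)(s)=\zeta(s)F(s)+O(1/T). \]
\end{proposition}

\begin{proof}
Fix $d\le T^\alpha$. Let $g(v)=1-\chi((v+\log d)/\ell)$ for $v\ge0$, and $g(v)=0$ for $v<0$. Then $g$ is smooth with bounded derivatives, vanishes for $v\le(1+\beta)\ell$, and equals $1$ for $v\ge C\ell$. Let $r\ge2$ and let $B_r$ be the Bernoulli polynomial. For $\Re z>1$, the Euler--Maclaurin formula and $r$ integrations by parts in its main term give
\begin{align*}
\zeta(z)-\sum_{n\ge1}n^{-z}\chi\Big(\frac{\log dn}{\ell}\Big)&=\frac1{(z-1)^r}\int e^{(1-z)v}g^{(r)}(v)\,\dd v\\
&\quad+\frac{(-1)^{r+1}}{r!}\int_1^\infty B_r(\{x\})\frac{\dd^r}{\dd x^r}\big(x^{-z}g(\log x)\big)\,\dd x.
\end{align*}
Both sides continue analytically to $z=s$. There the first term is $O_r(T^{C-r})$. The derivative in the second term is $O_r(T^rx^{-1/2-r})$ and vanishes for $x\le T^{1+\beta}$, so that term is $O_r(T^{C-r\beta})$. Here $C$ is independent of $r$. Multiply by $f(d)d^{-s}$, sum over $d$, and take $r$ large.
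\end{proof}

Now fix $a\ge0$ and $b>a+1$, and put $\beta=(b-a-1)/5$. Choose cutoffs such that
\begin{align*}
\phi_1&=1\text{ on }[0,a+\beta],&\phi_1&=0\text{ on }[a+2\beta,\infty),\\
\chi&=1\text{ on }[0,b-2\beta],&\chi&=0\text{ on }[b-\beta,\infty),\\
\phi_2&=1\text{ on }[0,b-\beta],&\phi_2&=0\text{ on }[b-\beta/2,\infty).
\end{align*}
Let $\psi=\phi_2-\phi_1$. Then $|\psi|\le1$, and on $[0,\infty)$ the function $\psi$ is supported in $[a+\beta,b-\beta/2]$. This will be the cutoff in Theorem~\ref{t:Band}. The defect of the truncation $\Theta_{\phi_1}$ depends only on this band of $\theta$:

\begin{proposition}\label{p:Defect}
For $T\le t\le3T$,
\[ 1-\zeta(s)\Theta_{\phi_1}(s)=\frac\ell{2\pi}\int_{|h|\le T/8}\zeta(s+ih)\,\Theta_\psi(s+ih)\,\hat\chi(i\ell h)\,\dd h+O(1/T). \]
\end{proposition}

\begin{proof}
For $n\le T^{b-\beta}$, the $n$th coefficient of $\zeta\Theta_{\phi_2}$ is $\sum_{d\mid n}\mu(d)$. Hence $\D_\chi(\zeta\Theta_{\phi_2})=1$. Since $b-2\beta=(a+2\beta)+1+\beta$, Proposition~\ref{p:Banded} gives $\D_\chi(\zeta\Theta_{\phi_1})(s)=\zeta(s)\Theta_{\phi_1}(s)+O(1/T)$. Subtracting,
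\[ 1-\zeta(s)\Theta_{\phi_1}(s)=\D_\chi(\zeta\Theta_\psi)(s)+O(1/T). \]
Apply \eqref{eq:Truncation} with $u_0=\ell$ and move the line to $\Re u=0$. We cross one pole, at $u=\ell(1-s)$. By \eqref{eq:Cutoff} and the polynomial growth of $\zeta$, its residue and the part of the new line with $|u|>\ell T/8$ both contribute $O(T^C\exp(-cT^{9/10}))$.
\end{proof}

\section{Proof of Dirichlet polynomial results}\label{s:Polynomial}

We assume RH in this section. Our aim is to show that dividing $\theta$ by the single number $\bt(t)$ leaves a function of at most exponential size on the region
\[ \U_t=\big\{u\in\C:\Re u\ge\max\big(2m(t),|\Im u|^{4/5}\big)\big\}. \]
The exponent $4/5$ is smaller than the exponent $9/10$ in \eqref{eq:Cutoff}. The decay of $\hat\phi$ will therefore beat this growth along the boundary of $\U_t$, however long the truncation is.

\begin{proposition}\label{p:Strip}
There is an absolute constant $C$ such that for $T/2\le t\le3T$ and $u\in\U_t$,
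\[ e^{-C\Re u}\le|\zeta(s+u/\ell)\,\bt(t)|\le e^{C\Re u}. \]
\end{proposition}

We need two lemmas. The first does not use RH.

\begin{lemma}\label{l:Level}
For $t\in\R$ and $j\ge J(t)$ we have $\log|\bt_j(t)|=\log|\bt(t)|+O(2^j)$.
\end{lemma}

\begin{proof}
The $n$th block contributes $-\Re P_n(s)+O(1)$ to the logarithm. For $J(t)\le n<j$ this is $O(2^{3n/4})$. Now sum over $n$.
\end{proof}

\begin{lemma}\label{l:Selberg}
Let $T/2\le t\le3T$ and $j\ge J(t)$, and suppose that $y=y_{j+1}\ge4$. Let $u\in R_j'$ with $\Re u\ge0$, and put $\tau=t+\Im u/\ell$. Then
\[ \Sigma_y(s+u/\ell)=-\log\bt_j(t)+O(2^j), \]
where $\log\bt_j$ is the sum of the principal logarithms of the factors. Moreover \eqref{eq:SelbergLog} and \eqref{eq:SelbergS} apply at height $\tau$, with $\sigma_1=\half+2^{j+1}/\ell$ and $E\ll2^j$.
\end{lemma}

\begin{proof}
Write $z=s+u/\ell$, and note that $y^2=y_j$ and $1/\log y=2^{j+1}/\ell$. For $n\ge j$ we have $R_j'\subset R_n'$, and the disc of radius $2^n$ about any point of $R_n'$ lies in $R_n$. Tameness and Cauchy's estimate give
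\begin{equation}\label{eq:Cauchy}
|P_n^{(r)}(s+u'/\ell)|\ll2^{3n/4}(\ell/2^n)^r,\qquad u'\in R_j',\ n\ge j,\ r=0,1,2.
\end{equation}
The primes contribute to $\Sigma_y(z)$ exactly
\begin{equation}\label{eq:PrimePart}
\sum_{n\ge j}P_n(z)+P_j(z)+\frac{P_j'(z)}{\log y}.
\end{equation}
The last two terms are $O(2^{3j/4})$. Integrating \eqref{eq:Cauchy} with $r=1$ along the segment from $0$ to $u$,
\[ \sum_{n\ge j}|P_n(z)-P_n(s)|\ll|u|\sum_{n\ge j}2^{-n/4}\ll2^{5j/4}2^{-j/4}=2^j. \]
So \eqref{eq:PrimePart} equals $\sum_{p\le y_j}p^{-s}+O(2^j)$.

The squares of primes contribute $\half\sum_{p\le y_j}p^{-2z}+O(1)$, because the sum of $1/p$ over $\sqrt y<p\le y^2$ is bounded. Since $|p^{-2u/\ell}-1|\le2|u|(\log p)/\ell$, replacing $z$ by $s$ here costs $O(|u|(\log y)/\ell)=O(2^{j/4})$. Higher prime powers contribute $O(1)$. The first claim follows, as
\[ -\log\bt_j(t)=\sum_{p\le y_j}\big(p^{-s}+\half p^{-2s}\big)+O(1). \]

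By \eqref{eq:Cauchy}, the derivative of \eqref{eq:PrimePart} is $O(\ell2^{-j/4})$. The other prime powers contribute $O(\log y)$ to $\Sigma_y'(z)$. Hence $\Sigma_y'(z)\ll2^j\log y$. This holds in particular with $u$ replaced by $2^{j+1}+i\Im u\in R_j'$, that is, at $z=\sigma_1+i\tau$. Finally, $y\ge4$ implies $2^j\le\ell$, so that $|\tau-t|\le8\ell^{1/4}$. Thus $y\le\tau^2$ and $\log\tau\ll2^j\log y$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:Strip}]
Given $u\in\U_t$, choose $j\ge J(t)$ with $2\cdot2^j\le\Re u<4\cdot2^j$. Then $|\Im u|\le(4\cdot2^j)^{5/4}$, so $u\in R_j'$. By Lemma~\ref{l:Level} it suffices to prove
\[ \log|\zeta(s+u/\ell)\,\bt_j(t)|=O(2^j). \]
If $y_{j+1}\ge4$, this follows from \eqref{eq:SelbergLog} and Lemma~\ref{l:Selberg}. If $y_{j+1}<4$, then $\Re(s+u/\ell)>\half+1/\log4>1.2$ and $y_j<16$. In that case both factors are bounded above and away from zero.
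\end{proof}

For the lower bound we also need information on the critical line.

\begin{lemma}\label{l:Line}
Let $T\le t\le2T$.
\begin{enumerate}[a.]
\item For $|h|\le T/4$ we have $|\zeta(s+ih)\,\bt(t)|\le\exp\big(Cm(t)+C|\ell h|^{4/5}\big)$.
\item There is an absolute constant $j_0$ with the following property. If $j\ge\max(j_0,J(t))$ and $T$ is large in terms of $j$, then $\zeta(\half+i\gamma)=0$ for some $\gamma\in[t,t+2^{5j/4}/\ell]$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first part let $\xi=\max(2m(t),|\ell h|^{4/5})$. Integrating \eqref{eq:Monotone} gives $|\zeta(s+ih)|\le e^{C\xi}|\zeta(s+ih+\xi/\ell)|$. Now apply Proposition~\ref{p:Strip} with $u=\xi+i\ell h$.

For the second part let $h=2^{5j/4}/\ell$. We may suppose that neither $t$ nor $t+h$ is the ordinate of a zero. For large $T$ we have $y_{j+1}\ge4$. By \eqref{eq:SelbergS} and Lemma~\ref{l:Selberg}, both $\pi S(t)$ and $\pi S(t+h)$ equal $-\Im\log\bt_j(t)+O(2^j)$. By the Riemann--von Mangoldt formula \cite[\S9.3]{Titchmarsh}, the number of ordinates in $[t,t+h]$ is
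\[ \frac1{2\pi}\int_t^{t+h}\log\frac\tau{2\pi}\,\dd\tau+S(t+h)-S(t)+O(1/T)\ge\frac{2^{5j/4}}7-C2^j. \]
This is positive once $j_0$ is large enough.
\end{proof}

We can now prove the results on Dirichlet polynomials.

\begin{proof}[Proof of Theorem~\ref{t:Pointwise}]
Put $\lambda=L/\ell\in[A^{-1},A]$ and $u_0=\max(\ell,2m(t))$. Rescaling \eqref{eq:Truncation},
\[ \Theta_{\phi,L}(s)=\frac\lambda{2\pi i}\int_{\Re u=u_0}\theta(s+u/\ell)\,\hat\phi(\lambda u)\,\dd u. \]
On RH the integrand is analytic for $\Re u>0$, and we move the contour to $\partial\U_t$. On the connecting segments at large height $v=\Im u$ we have $\ell\le\Re u\le|v|^{4/5}$. There $\theta(s+u/\ell)$ is bounded, so their contribution tends to zero by \eqref{eq:Cutoff}.

On $\partial\U_t$ we have $|\dd u|\le2\,\dd v$ and $\Re u\le2m(t)+|v|^{4/5}$. Proposition~\ref{p:Strip} and \eqref{eq:Cutoff} give
\[ |\Theta_{\phi,L}(s)|\ll|\bt(t)|\int_\R\exp\big(Cm(t)+C|v|^{4/5}-c|v|^{9/10}\big)\,\dd v\ll e^{Cm(t)}|\bt(t)|, \]
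with constants depending only on $\phi$ and $A$. Since $m(t)\ge2$, the implied constant can be absorbed into the exponent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:Moments}]
For bounded $T$ the statement is trivial. For large $T$, combine Theorem~\ref{t:Pointwise} with the case $h=0$ of Theorem~\ref{t:Model}, and use $\sum_{p\le T}1/p=\log\log T+O(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:Band}]
Let $\mathcal G_j=\{t\in[T,2T]:J(t)\le j\}$. We first show that for a suitable absolute constant $j\ge j_0$,
\begin{equation}\label{eq:ModelLower}
\int_{\mathcal G_j}|\bt(t)|^2\,\dd t\gg T\log T.
\end{equation}
Fix a cutoff $\phi_0$ equal to $1$ on $[0,1/3]$ and to $0$ on $[1/2,\infty)$. By \eqref{eq:MVT},
\[ \int_T^{2T}|\Theta_{\phi_0}(s)|^2\,\dd t\gg T\sum_{n\le T^{1/3}}\frac{\mu(n)^2}n\gg T\log T. \]
By Theorem~\ref{t:Pointwise}, the same lower bound holds for $\int_T^{2T}W_B^2$ with some absolute $B$. On $[T,2T]\setminus\mathcal G_j$ we have $W_B^2\le e^{-2^j}W_{B+1}^2$, so by Theorem~\ref{t:Model} this set contributes $O(e^{-2^j}T\log T)$. Fix $j\ge j_0$ so large that this is at most half of the lower bound. As $W_B\le e^{B2^j}|\bt|$ on $\mathcal G_j$, we obtain \eqref{eq:ModelLower}.

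Now let $t\in\mathcal G_j$, and take $\gamma$ from Lemma~\ref{l:Line}b. Apply Proposition~\ref{p:Defect} at the point $\half+i\gamma$, where its left-hand side is $1$. Since $\ell|\gamma-t|$ is bounded, we may recentre the integral at $t$ and use \eqref{eq:Cutoff} to get
\[ 1\ll\ell\int_{|h|\le T/4}|\zeta(s+ih)\,\Theta_\psi(s+ih)|\,e^{-c|\ell h|^{9/10}}\,\dd h. \]
Multiplying by $|\bt(t)|$ and using Lemma~\ref{l:Line}a,
\[ |\bt(t)|\ll\int_{|h|\le T/4}|\Theta_\psi(s+ih)|\;\ell\exp\big(C|\ell h|^{4/5}-c|\ell h|^{9/10}\big)\,\dd h. \]
The kernel on the right has bounded integral. Squaring, applying the Cauchy--Schwarz inequality and integrating over $\mathcal G_j$, we find
\[ \int_{\mathcal G_j}|\bt(t)|^2\,\dd t\ll\int_{T/2}^{3T}|\Theta_\psi(s)|^2\,\dd t. \]
Together with \eqref{eq:ModelLower}, this proves the theorem.
\end{proof}

\section{Short interval results}\label{s:Intervals}

Let $F(s)=\sum f(n)n^{-s}$ be a Dirichlet polynomial and $0<\delta\le1$. Plancherel's theorem for the Mellin transform gives
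\begin{equation}\label{eq:Plancherel}
\int_0^\infty\Big|\sum_{x<n\le x+\delta x}f(n)\Big|^2\frac{\dd x}{x^2}=\frac1{2\pi}\int_\R|F(s)|^2|\kappa_\delta(t)|^2\,\dd t,\qquad\kappa_\delta(t)=\frac{(1+\delta)^s-1}{s}.
\end{equation}
We have $|\kappa_\delta(t)|\ll\min(\delta,1/|t|)$ for all $t$. We also have $|\kappa_\delta(t)|\gg\delta$ for $|t|\le3/\delta$, because $(e^z-1)/z$ has no zeros in $|z|\le4$. All our polynomials have real coefficients, so it is enough to estimate integrals over $t\ge0$.

\begin{proof}[Proof of Theorem~\ref{t:Main}a]
For the upper bound, take a cutoff $\phi$ equal to $1$ on $[0,b+1]$ and to $0$ on $[b+2,\infty)$. The coefficients of $\Theta_\phi$ agree with $\mu$ up to $T^{b+1}$. By \eqref{eq:Plancherel} with $\delta=1/T$, the integral in the theorem is
\[ \ll\int_0^\infty|\Theta_\phi(s)|^2\min(T^{-2},t^{-2})\,\dd t. \]
By \eqref{eq:Crude}, the range $t\le T^{1/2}$ contributes $O(1/T)$. For $U\ge T^{1/2}$ we have
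\[ \int_U^{2U}|\Theta_\phi(s)|^2\,\dd t\ll_bU\log T. \]
This follows from Theorem~\ref{t:Moments} at height $U$ if $U\le T^{b+2}$, and from \eqref{eq:MVT} otherwise. Summing over dyadic $U$ gives $O_b((\log T)/T)$.

For the lower bound, take $\psi$ from Theorem~\ref{t:Band} and put
\[ G(x)=\sum_{x<n\le x+x/T}\mu(n)\,\psi\Big(\frac{\log n}\ell\Big). \]
For large $T$ this vanishes unless $T^a\le x\le T^b$. So \eqref{eq:Plancherel} and Theorem~\ref{t:Band} give
\[ \int_{T^a}^{T^b}|G(x)|^2\frac{\dd x}{x^2}\gg\frac{\log T}T. \]
The weight in $G(x)$ has total variation $O(1/T)$ on $[x,x+x/T]$, and Littlewood's bound gives $M(y)\ll_b y^{1/2}T^{1/4}$ for $y\le2T^b$. By partial summation,
\[ G(x)=\psi\Big(\frac{\log x}\ell\Big)\Big(M\Big(x+\frac xT\Big)-M(x)\Big)+O\big(x^{1/2}T^{-3/4}\big). \]
The square of the error term contributes $O(T^{-3/2}\log T)$ to the integral. Since $|\psi|\le1$, the lower bound follows.
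\end{proof}

For the remaining two parts, fix a cutoff $\phi$ equal to $1$ on $[0,2]$. We write $\tilde w(z)=\int_0^\infty w(y)y^{z-1}\,\dd y$ for the Mellin transform.

\begin{proof}[Proof of Theorem~\ref{t:Main}b]
We first pass to intervals of proportional length, as in \cite{SaffariVaughan77}. For $2H\le v\le3H$,
\[ |M(x+H)-M(x)|^2\le2|M(x+v)-M(x)|^2+2|M(x+v)-M(x+H)|^2. \]
Average over $v$ and $x$. Substitute $v=\delta x$ in the first term, and $x'=x+H$, $v-H=\delta x'$ in the second. This gives
\[ V(X,H)\ll\sup_{0<\delta\le3H/X}\frac1X\int_X^{3X}|M(x+\delta x)-M(x)|^2\,\dd x. \]
Fix a smooth $w$ that equals $1$ on $[1,4]$ and is supported in $[1/2,5]$, and let $F(s)=\sum\mu(n)w(n/X)n^{-s}$. By \eqref{eq:Plancherel},
\begin{equation}\label{eq:VarianceBound}
V(X,H)\ll X\int_0^\infty|F(s)|^2\min(H/X,1/t)^2\,\dd t.
\end{equation}
With $\Theta=\Theta_{\phi,\log X}$, Mellin inversion gives
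\begin{equation}\label{eq:Dyadic}
F(s)=\frac1{2\pi}\int_\R\Theta(s+ih)\,\tilde w(ih)X^{ih}\,\dd h,
\end{equation}
and $\tilde w(ih)$ decays faster than any power of $|h|$. By \eqref{eq:Crude}, $F(s)\ll X^{\eps/8}$ for $0\le t\le X^{\eps/2}$. This range contributes $O(H^2X^{-1+3\eps/4})=O(H)$ to \eqref{eq:VarianceBound}. Summing dyadically, it remains to show that
\begin{equation}\label{eq:DyadicGoal}
\int_U^{2U}|F(s)|^2\,\dd t\ll_\eps U\sqrt{\log X},\qquad U\ge X^{\eps/2}.
\end{equation}

For $U\ge X$ this follows from \eqref{eq:MVT}. For $U<X$, the part of \eqref{eq:Dyadic} with $|h|>U/4$ is $O(1)$ by \eqref{eq:Crude}. On the rest we apply Theorem~\ref{t:Pointwise} with $U$ in place of $T$. The integral in \eqref{eq:DyadicGoal} is then
\[ \ll U+\iint|\tilde w(ih_1)\tilde w(ih_2)|\int_0^{3U}W_B(t)W_B(t+h_2-h_1)\,\dd t\,\dd h_1\,\dd h_2. \]
Put $h=h_2-h_1$. By Theorem~\ref{t:Model} with $k=1$, the inner integral is
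\[ \ll U\exp\Big(\frac12\sum_{p\le U}\frac{1+\cos(h\log p)}p\Big)\ll U\sqrt{\log U}\;\Big|\zeta\Big(1+\frac1{\log U}+ih\Big)\Big|^{1/2}, \]
where the last step uses the Euler product and Mertens' estimates. The zeta value is $O(|h|^{-1}+\log(2+|h|))$. Its square root is therefore locally integrable and grows slowly, which proves \eqref{eq:DyadicGoal}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:Main}c]
The bound is trivial for $H\le\Delta$, so let $H>\Delta$. Choose a smooth $w$ with values in $[0,1]$ that equals $1$ on $[x,x+H]$, is supported in $[x-\Delta,x+H+\Delta]$, and satisfies $w^{(r)}\ll\Delta^{-r}$ for $r=1,2$. With $\Theta=\Theta_{\phi,\log x}$,
\[ M(x+H)-M(x)=\sum_n\mu(n)w(n)+O(\Delta)=\frac1{2\pi}\int_\R\Theta(s)\tilde w(s)\,\dd t+O(\Delta). \]
Integrating by parts up to twice,
\[ |\tilde w(s)|\ll\sqrt x\,\min\Big(\frac Hx,\frac1{|t|},\frac x{\Delta t^2}\Big). \]
By \eqref{eq:Crude}, the ranges $|t|\le x^{\eps/2}$ and $|t|\ge x$ contribute $O(\sqrt x)$. For $x^{\eps/2}\le U\le x$, Theorem~\ref{t:Moments} with $k=1/2$ gives $\int_U^{2U}|\Theta(s)|\,\dd t\ll_\eps U(\log x)^{1/4}$. Summing over dyadic $U$, the remaining range contributes
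\[ \ll_\eps\Delta\sum_U\min\Big(\frac{UH}x,1,\frac x{\Delta U}\Big)\ll\Delta\log(2+H/\Delta).\qedhere \]
\end{proof}

\appendix

\section{Proof of the moment bound for the model}

The Euler product over tame blocks can be replaced by a short Dirichlet polynomial. The $j$th block fails to be tame with frequency about $\exp(-cj2^j)$, which outweighs a loss of $\exp(C2^j)$ for any $C$. This is why $B$ may be arbitrary, and hence why our truncations may be arbitrarily long.

\begin{proof}[Proof of Theorem~\ref{t:Model}]
Constants may depend on $B$ and $k$, but not on $h$. Let $\mathcal S$ denote the exponential in the statement, and let $j_1$ be a large constant. We split $[0,3T]$ into the sets
\[ \mathcal E_j=\{t\in[0,3T]:\max(J(t),J(t+h),j_1)=j\},\qquad j\ge j_1. \]
By Lemma~\ref{l:Level}, on $\mathcal E_j$ we have
\begin{equation}\label{eq:Envelope}
W_B(t)^kW_B(t+h)^k\le e^{C2^j}|\bt_j(t)\bt_j(t+h)|^k.
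\end{equation}

We first replace the right-hand side by a Dirichlet polynomial. For $n\ge j$ and $|z|\le5/4$, put
\[ F_n(z)=\prod_{y_{n+1}<p\le y_n}(1-zp^{-s})^{k/2}(1-zp^{-s-ih})^{k/2}=\sum_d\frac{f(d)z^{\Omega(d)}}{d^s}. \]
Here $d$ runs over the integers composed of primes from the $n$th block, and $\Omega(d)$ counts prime factors with multiplicity. The function $f$ is multiplicative and independent of $t$. It satisfies $f(p)=-\frac k2(1+p^{-ih})$, and $|f(p^\nu)|$ is at most the $\nu$th Taylor coefficient of $(1-x)^{-k}$. Consequently
\begin{equation}\label{eq:Coefficients}
\prod_{p\le T}\sum_{\nu\ge0}\frac{|f(p^\nu)|^2}{p^\nu}\ll\mathcal S.
\end{equation}
Let $G_n(t)$ be the part of the series for $F_n(1)$ with $\Omega(d)\le2^{7n/8}$.

Suppose $t\in\mathcal E_j$. The $n$th block is tame at both $t$ and $t+h$, and $|z|p^{-1/2}<0.9$. Hence $|\log F_n(z)|\le C2^{3n/4}$ for $|z|\le5/4$, with $C$ independent of $j_1$. Cauchy's estimate for the Taylor coefficients of $F_n$ gives
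\[ |F_n(1)-G_n(t)|\le5\,(4/5)^{2^{7n/8}}e^{2C2^{3n/4}}|F_n(1)|\le2^{-n}|F_n(1)|, \]
provided $j_1$ is large. With $G=\prod_{n\ge j}G_n$, it follows that
\begin{equation}\label{eq:Replace}
|\bt_j(t)\bt_j(t+h)|^k=\prod_{n\ge j}|F_n(1)|^2\ll|G(t)|^2,\qquad t\in\mathcal E_j.
\end{equation}
The polynomial $G_n$ has length at most $T^{2^{-n/8}}$, so $G$ has length at most $T^{1/2}$ if $j_1$ is large. As a polynomial in the functions $d^{-it}$, its squared coefficients have sum $O(\mathcal S)$ by \eqref{eq:Coefficients}. By \eqref{eq:MVT}, the set $\mathcal E_{j_1}$ therefore contributes $O(T\mathcal S)$.

Now let $j>j_1$ and $r=2^{j-2}$. For $t\in\mathcal E_j$, block $j-1$ fails to be tame at $t$ or at $t+h$. Let $R^+$ be the set of points within distance $1$ of $R_{j-1}$, which has area $O(2^{3j})$. Since $|P_{j-1}|^{2r}$ is subharmonic,
\begin{equation}\label{eq:Amplifier}
1\le2^{-3(j-1)r/2}\sum_{h'\in\{0,h\}}\iint_{R^+}|P_{j-1}(s+ih'+u/\ell)|^{2r}\,\dd\Re u\,\dd\Im u,\qquad t\in\mathcal E_j.
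\end{equation}
Fix $h'$ and $u\in R^+$. For $p\le y_{j-1}$ we have $|p^{-u/\ell}|\le e^6$. Thus $P_{j-1}(s+ih'+u/\ell)^r$ is a Dirichlet polynomial of length at most $y_{j-1}^r=T^{1/2}$, and its squared coefficients have sum at most
\[ r!\,\Big(e^{12}\sum_{y_j<p\le y_{j-1}}\frac1p\Big)^r\le(Cr)^r. \]
It involves only primes above $y_j$, while $G$ involves only primes up to $y_j$. The product of the two polynomials therefore has length at most $T$, and its squared coefficients have sum $O((Cr)^r\mathcal S)$.

Combine \eqref{eq:Envelope}, \eqref{eq:Replace} and \eqref{eq:Amplifier}, extend the integration to all of $[0,3T]$, and apply \eqref{eq:MVT}. We obtain
\[ \int_{\mathcal E_j}W_B(t)^kW_B(t+h)^k\,\dd t\ll e^{C2^j}2^{3j}\,2^{-3(j-1)r/2}(Cr)^r\,T\mathcal S\ll e^{C2^j}\,2^{-j2^j/8}\,T\mathcal S. \]
The sum over $j$ converges, which completes the proof.
\end{proof}

\begin{thebibliography}{99}

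\bibitem{BuiFlorea24}
H.~M. Bui and A.~Florea.
\newblock Negative moments of the Riemann zeta-function.
\newblock {\em J. Reine Angew. Math.}, 806:247--288, 2024.

\bibitem{BFH26}
H.~M. Bui, A.~Florea, and A.~Heycock.
\newblock Small values of the Riemann zeta-function near the critical line.
\newblock {\em arXiv preprint arXiv:2610.27591}, 2026.

\bibitem{Burnol02}
J.-F. Burnol.
\newblock A lower bound in an approximation problem involving the zeros of the Riemann zeta function.
\newblock {\em Adv. Math.}, 170:56--70, 2002.

\bibitem{Chinis22}
J.~Chinis.
\newblock On the Liouville function in short intervals.
\newblock {\em Int. Math. Res. Not.}, 2022.

\bibitem{Cramer20}
H.~Cram\'er.
\newblock Some theorems concerning prime numbers.
\newblock {\em Ark. Mat. Astr. Fys.}, 15(5), 1920.

\bibitem{GoldstonGonek90}
D.~A. Goldston and S.~M. Gonek.
\newblock A note on the number of primes in short intervals.
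\newblock {\em Proc. Amer. Math. Soc.}, 108:613--620, 1990.

\bibitem{Gonek89}
S.~M. Gonek.
\newblock On negative moments of the Riemann zeta-function.
\newblock {\em Mathematika}, 36:71--88, 1989.

\bibitem{GoodChurchhouse68}
I.~J. Good and R.~F. Churchhouse.
\newblock The Riemann hypothesis and pseudorandom features of the M\"obius sequence.
\newblock {\em Math. Comp.}, 22:857--861, 1968.

\bibitem{Harper13}
A.~J. Harper.
\newblock Sharp conditional bounds for moments of the Riemann zeta function.
\newblock {\em arXiv preprint arXiv:1305.4618}, 2013.

\bibitem{Harper23}
A.~J. Harper.
\newblock The typical size of character and zeta sums is $o(\sqrt x)$.
\newblock {\em arXiv preprint arXiv:2301.04390}, 2023.

\bibitem{Hormander}
L.~H\"ormander.
\newblock {\em The Analysis of Linear Partial Differential Operators I}.
\newblock Springer, 2nd edition, 1990.

\bibitem{KeatingRudnick16}
J.~P. Keating and Z.~Rudnick.
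\newblock Squarefree polynomials and M\"obius values in short intervals and arithmetic progressions.
\newblock {\em Algebra Number Theory}, 10:375--420, 2016.

\bibitem{Koch01}
H.~von Koch.
\newblock Sur la distribution des nombres premiers.
\newblock {\em Acta Math.}, 24:159--182, 1901.

\bibitem{MaierMontgomery09}
H.~Maier and H.~L. Montgomery.
\newblock The sum of the M\"obius function.
\newblock {\em Bull. Lond. Math. Soc.}, 41:213--226, 2009.

\bibitem{MR16}
K.~Matom\"aki and M.~Radziwi\l\l.
\newblock Multiplicative functions in short intervals.
\newblock {\em Ann. of Math.}, 183:1015--1056, 2016.

\bibitem{MV74}
H.~L. Montgomery and R.~C. Vaughan.
\newblock Hilbert's inequality.
\newblock {\em J. London Math. Soc. (2)}, 8:73--82, 1974.

\bibitem{Radziwill12}
M.~Radziwi\l\l.
\newblock Limitations to mollifying $\zeta(s)$.
\newblock {\em arXiv preprint arXiv:1207.6583}, 2012.

\bibitem{RS15}
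M.~Radziwi\l\l\ and K.~Soundararajan.
\newblock Moments and distribution of central $L$-values of quadratic twists of elliptic curves.
\newblock {\em Invent. Math.}, 202:1029--1068, 2015.

\bibitem{Rodgers17}
B.~Rodgers.
\newblock Tail bounds for counts of zeros and eigenvalues, and an application to ratios.
\newblock {\em Comment. Math. Helv.}, 92:311--347, 2017.

\bibitem{SaffariVaughan77}
B.~Saffari and R.~C. Vaughan.
\newblock On the fractional parts of $x/n$ and related sequences. II.
\newblock {\em Ann. Inst. Fourier}, 27(2):1--30, 1977.

\bibitem{Selberg43}
A.~Selberg.
\newblock On the normal density of primes in small intervals, and the difference between consecutive primes.
\newblock {\em Arch. Math. Naturvid.}, 47(6):87--105, 1943.

\bibitem{Selberg44}
A.~Selberg.
\newblock On the remainder in the formula for $N(T)$, the number of zeros of $\zeta(s)$ in the strip $0<t<T$.
\newblock {\em Avh. Norske Vid. Akad. Oslo. I}, no.~1, 1944.

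\bibitem{Sound09a}
K.~Soundararajan.
\newblock Partial sums of the M\"obius function.
\newblock {\em J. Reine Angew. Math.}, 631:141--152, 2009.

\bibitem{Sound09b}
K.~Soundararajan.
\newblock Moments of the Riemann zeta function.
\newblock {\em Ann. of Math.}, 170:981--993, 2009.

\bibitem{Titchmarsh}
E.~C. Titchmarsh.
\newblock {\em The Theory of the Riemann Zeta-Function}.
\newblock 2nd edition, revised by D.~R. Heath-Brown. Oxford University Press, 1986.

\bibitem{WangXu24}
V.~Y. Wang and M.~W. Xu.
\newblock Harper's beyond square-root conjecture.
\newblock {\em arXiv preprint arXiv:2405.04094}, 2024.

\bibitem{Wormell23}
C.~Wormell.
\newblock Orthogonal polynomial approximation and Extended Dynamic Mode Decomposition in chaos.
\newblock {\em arXiv preprint arXiv:2305.08074}, 2023.

\end{thebibliography}

\end{document}
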